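\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Symplectic cobordisms and the transverse invariant in link Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\bw{\mathbf{w}}
\newcommand\bz{\mathbf{z}}
\newcommand\bx{\mathbf{x}}
\newcommand\s{\mathfrak{s}}
\newcommand\kk{\mathfrak{k}}
\newcommand\tm{\mathfrak{t}^-}
\newcommand\that{\widehat{\mathfrak{t}}}
\newcommand\hfl{\widehat{HFL}}
\newcommand\hflm{HFL^-}
\newcommand\F{\mathbb{F}}
\newcommand\spinc{\mathrm{Spin}^c}
\newcommand\Imag{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the transverse invariant in link Floer homology is natural with respect to symplectic surfaces in strong symplectic cobordisms, provided that every component of the surface reaches the convex end. This extends Baldwin's theorem for a single positive crossing, and removes the Weinstein and ascending hypotheses from later work of Juh\'asz, Miller and Zemke. We deduce that the Heegaard Floer contact invariant is natural under strong symplectic cobordisms, and that the GRID invariants obstruct Lagrangian cobordisms which need not be decomposable.
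\end{abstract}

\maketitle

\section{Introduction}

Transverse links are the natural boundaries of symplectic surfaces. Such a surface, in a symplectic cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, joins a transverse link $T_-\subset Y_-$ to a transverse link $T_+\subset Y_+$. The adjunction formula relates the self-linking numbers of the two links, and one would like to know how their finer invariants are related.

The invariant studied here was defined for links in the standard 3-sphere by Ozsv\'ath, Szab\'o and Thurston \cite{ost}, who called it $\theta$, and for null-homologous knots in other contact manifolds by Lisca, Ozsv\'ath, Stipsicz and Szab\'o \cite{loss}. Baldwin, Vela-Vick and V\'ertesi gave a common generalization of the two \cite{bvv}. We denote its minus and hat versions by $\tm(T)$ and $\that(T)$.

In \cite{bal}, Baldwin constructed a map from the link Floer homology of the closed braid $T_{w\sigma_i}$ to that of $T_w$ which preserves $\theta$, and used it to build a comultiplication. These two braids cobound the simplest of symplectic surfaces, a single positive band. Similar results are now known for decomposable Lagrangian cobordisms \cite{blw} and for certain Lagrangian concordances \cite{bs,gj}, and Tovstopyat-Nelip has extended the comultiplication to all open books \cite{tn}. The most general naturality theorem to date is that of Juh\'asz, Miller and Zemke \cite{jmz}. It applies to \emph{ascending} surfaces with positive critical points in \emph{Weinstein} cobordisms.

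The proof in \cite{jmz} cuts the cobordism into elementary contact-geometric pieces, and such a decomposition need not exist. Ascending surfaces in a symplectization are ribbon, whereas Dimitroglou Rizell and Golovko have found Lagrangian concordances, and hence symplectic ones, which are not ribbon \cite{dg1,dg2}. The ambient cobordism is a second difficulty. The contact class $c(\xi)$ of Ozsv\'ath and Szab\'o \cite{oscontact} is natural under Stein cobordisms, but whether it is natural under strong symplectic cobordisms is a question of Hedden and Tovstopyat-Nelip \cite{ht}; see \cite{iida} for its recent status. Echeverria proved the analogous statement in monopole Floer homology \cite{ech}, but the isomorphism between the two theories is not known to respect general cobordism maps.

In this paper we dispense with both hypotheses. Recall that a link cobordism map depends on a \emph{decoration}, which divides the surface $S$ into subsurfaces $S_\bw$ and $S_\bz$ containing the two kinds of basepoints. We call a decoration \emph{rooted} if each component of $S_\bw$ is a disk containing exactly one of the $\bw$ basepoints of $T_+$. (This is modeled on the anti-arboreal condition of \cite{jmz}.) Rooted decorations exist exactly when every component of $S$ meets $Y_+$. In a Liouville cobordism that is automatic, by Stokes' theorem. We work over $\F=\mathbb{Z}/2$ with connected, non-empty 3-manifolds, and we write $\s_\omega$ for the canonical $\spinc$ structure of a symplectic form $\omega$.

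\begin{theorem}\label{thm:main}
Let $(W,\omega)$ be a strong symplectic cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$. Let $S\subset W$ be a symplectic cobordism between non-empty transverse links $T_-$ and $T_+$, equipped with a rooted decoration. Then the map
$$F_{W,S,\s_\omega}:\hflm(-Y_+,-T_+)\rightarrow\hflm(-Y_-,-T_-)$$
induced by the turned-around cobordism sends $\tm(T_+)$ to $\tm(T_-)$. The corresponding map on $\hfl$ sends $\that(T_+)$ to $\that(T_-)$.
\end{theorem}

The links need not be null-homologous. Taking $S$ to be a thin tube answers the question of Hedden and Tovstopyat-Nelip.

\begin{theorem}\label{thm:contact}
If $(W,\omega)$ is a strong symplectic cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, then $F_{W,\s_\omega}:\widehat{HF}(-Y_+)\rightarrow\widehat{HF}(-Y_-)$, defined using any path from $Y_-$ to $Y_+$, sends $c(\xi_+)$ to $c(\xi_-)$.
\end{theorem}

We also obtain the following non-vanishing results.

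\begin{corollary}\label{cor:nonzero}
In the setting of Theorem \ref{thm:main}, if $\that(T_-)\neq0$ then $\that(T_+)\neq0$. If a non-empty transverse link $T$ bounds a symplectic surface without closed components in a strong filling, then $\that(T)\neq0$.
\end{corollary}

\begin{corollary}\label{cor:lag}
Suppose that a strong symplectic cobordism contains an oriented Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$, where both Legendrian links are non-empty, and that each of its components meets the convex end. If $\that$ is non-zero for the positive transverse pushoff of $\Lambda_-$, then it is non-zero for that of $\Lambda_+$.
\end{corollary}

In the symplectization of $S^3$, Corollary \ref{cor:lag} is the obstruction of Baldwin, Lidman and Wong \cite{blw}, without their assumption of decomposability.

Here is the idea of the proof. The transverse invariant of the binding of an open book generates an extremal Alexander grading, which has rank one. We use Donaldson's techniques to find a second symplectic surface $C$ such that $S\cup C$ runs from a binding to a binding. For grading reasons, the map induced by $S\cup C$ either preserves the invariant or kills it. To rule out the second possibility we twist along the surface until the concave end becomes fillable, and then appeal to the non-vanishing theorem for closed symplectic 4-manifolds. Forgetting $C$ gives Theorem \ref{thm:main}.

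Several of these ingredients are borrowed. Extremal gradings are used to characterize contact and transverse invariants in \cite{oscontact,bvv,tn}. The construction of open books from approximately holomorphic sections is due to Giroux and Mohsen \cite{gir}. The passage to closed manifolds follows Eliashberg \cite{eli}, Plamenevskaya \cite{pla} and Ghiggini \cite{ghi}.

\subsection*{Organization} Section \ref{sec:geom} contains the construction of $C$. In Section \ref{sec:hfl}, we collect what we need from link Floer homology and explain how to forget $C$. Section \ref{sec:bindings} treats cobordisms between bindings. The results above are proved in Section \ref{sec:proofs}.

\section{Symplectic cobordisms, transverse links and open books}\label{sec:geom}

A \emph{strong symplectic cobordism} is a compact connected symplectic manifold $(W,\omega)$ with $\partial W=-Y_-\sqcup Y_+$, such that $\omega=d(e^t\alpha_\pm)$ on collars of $Y_\pm=\{t=0\}$ for some contact forms $\alpha_\pm$. By attaching pieces of symplectizations, we may prescribe $\alpha_\pm$ up to constant factors. These primitives make $[\omega]$ a class in $H^2(W,\partial W;\mathbb{R})$, so its square $[\omega]^2$ is a real number. A \emph{symplectic cobordism} from $T_-$ to $T_+$ is a compact embedded symplectic surface in $W$ which agrees in the collars with the cylinders over the positively transverse links $T_\pm$.

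We will round corners several times. Suppose two symplectic surfaces meet along a common boundary curve $\ell$, with compatible orientations. Crossing $\ell$, one has velocity vectors $u_1$ and $u_2$ on the two sides with $\omega(u_i,\dot\ell)>0$. This inequality persists for convex combinations, so the corner can be rounded symplectically, also in compact families.

An open book with binding $L$ and fibration $\vartheta:Y\setminus L\to S^1$ \emph{supports} $\xi$ if $\xi$ has a contact form $\alpha$, called a \emph{Giroux form}, with $\alpha>0$ on $L$ and $d\alpha\wedge d\vartheta>0$ off $L$. By a \emph{binding} we always mean the binding of a supporting open book. If an oriented surface $\Sigma\subset W$ runs between bindings $L_\pm$ with pages $P_\pm$, we set
$$a=[P_-\cup\Sigma\cup-P_+]\in H_2(W).$$
Then $a\cdot a$ is the normal Euler number of $\Sigma$ relative to the page framings. We call a $\spinc$ structure $\s$ on $W$ \emph{balanced} if
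\begin{equation}\label{eq:balanced}
\langle c_1(\s),a\rangle=a\cdot a+\chi(\Sigma)+\chi(P_-)-\chi(P_+).
\end{equation}
If $\Sigma$ is symplectic then $\s_\omega$ is balanced, by the adjunction formula and the equality $sl(L_\pm)=-\chi(P_\pm)$.

\begin{lemma}\label{lem:giroux}
Let $\alpha$ be a contact form for $\xi$, and let $f:Y\to\mathbb{C}$ be a function such that $df|_\xi$ is an orientation-preserving isomorphism along $L=f^{-1}(0)$. Put $\vartheta=\arg f$. If $d(\alpha/|f|)\wedge d\vartheta>0$ on $Y\setminus L$, then $(L,\vartheta)$ supports $\xi$.
\end{lemma}

\begin{proof}
We need a smooth function $u$ on $Y$ with $d(e^u\alpha)\wedge d\vartheta>0$ off $L$. This inequality is a convex condition on $du$. Choose $u_1$ so that the Reeb field $R_1$ of $\alpha_1=e^{u_1}\alpha$ is tangent to $L$. Then $d\vartheta(R_1)=\Imag(df(R_1)/f)$ is bounded near $L$. The form $\alpha_1\wedge d|f|^2\wedge d\vartheta$ is smooth and positive near $L$. Hence $u_1-K|f|^2$ satisfies the inequality near $L$ for large $K$. Now let $u$ be a regularized minimum of $u_1-K|f|^2+K'$ and $-\log|f|$, with $K'$ large.
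\end{proof}

Our analytic input is Mohsen's relative version of the theorem of Donaldson \cite{don} and Auroux \cite{aur}.

\begin{theorem}[\cite{moh}]\label{thm:mohsen}
Let $(X,\omega,J)$ be an almost K\"ahler manifold, and let $\mathcal{L}$ and $\mathcal{E}$ be Hermitian line bundles with connections, where $\mathcal{L}$ has curvature $-i\omega$. Fix finitely many compact submanifolds of $X$. There are constants $\kappa,\eta>0$ such that, for all large $k$, the bundle $\mathcal{L}^k\otimes\mathcal{E}^{-1}$ has a section $s$ with the following properties.
\begin{enumerate}
\item $|\nabla^js|\le\kappa k^{j/2}$ and $|\nabla^j\bar\partial s|\le\kappa k^{j/2}$ for $j\le2$.
\item If $M$ is one of the submanifolds, then wherever $|s|<\eta$ on $M$, the map $\nabla s|_{TM}$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$.
\end{enumerate}
\end{theorem}

Mohsen achieves (2) along one submanifold by an arbitrarily small perturbation; for the twisting by $\mathcal{E}$, see the remark in \cite[\S2.3]{moh}. Since (2) is an open condition, the submanifolds can be treated in turn. They may have boundary, as such a submanifold lies in a closed submanifold of $X\times\mathbb{C}$, its double.

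\begin{proposition}\label{prop:divisor}
Let $S\subset(W,\omega)$ be a symplectic cobordism between non-empty links $T_\pm$, and suppose $[\omega]^2>0$. After deforming $\omega$ and blowing up finitely many points of $S$, there is a symplectic cobordism $C$ from $B_-$ to $B_+$, disjoint from the proper transform $\widetilde S$, such that:
\begin{enumerate}
\item the links $T_\pm\cup B_\pm$ are bindings;
\item every component of $C$ meets $Y_+$;
\item the class $a$ of $\widetilde S\sqcup C$ satisfies $a\cdot a=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\alpha_\pm$ so that $T_\pm$ consist of Reeb orbits. Perturb $\omega$ in the interior and rescale it so that $[\omega]/2\pi$ is integral; we keep $S$ symplectic and $[\omega]^2>0$. Let $X$ be obtained from $W$ by attaching symplectization ends, and let $W^+=W\cup([0,1]\times Y_+)\subset X$. There is a line bundle $\mathcal{L}$ with curvature $-i\omega$ which is trivialized on the collars and ends, with $\nabla=d-ie^t\alpha_\pm$ there. Choose a compatible $J$ which makes $S$ holomorphic, and which on the collars and ends preserves $\xi_\pm$ and sends $\partial_t$ to the Reeb field $R$.

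Let $\mathcal{E}$ be a line bundle with a section $\sigma$ vanishing transversely along $S$ (extended by cylinders), with $\nabla\sigma$ complex linear along $S$. Then $|\bar\partial\sigma|=O(|\sigma|)$ on $W$, and $|\nabla_R\sigma|=O(|\sigma|)$ on $Y_\pm$. Take $s$ as in Theorem \ref{thm:mohsen}, for the submanifolds $W^+$, $S$, $Y_\pm$, $\{1\}\times Y_+$ and $T_\pm$. Below, $k$ is large and all constants are independent of $k$.

The set $C=s^{-1}(0)\cap W$ is a symplectic surface which meets $S$ transversely and positively. On $T_\pm$ we have $|s|\ge\eta$, for dimension reasons. On $Y_\pm$, a complex linear map is exactly as surjective on $\xi_\pm$ as it is on $TY_\pm$ \cite[\S2.1]{moh}. Therefore
\begin{equation}\label{eq:levi}
|\partial_\xi s|\ge\tfrac12\eta\sqrt k\qquad\text{wherever }|s|<\eta,
\end{equation}
where $\partial_\xi$ and $\bar\partial_\xi$ denote restrictions to the contact planes. In particular, $B_\pm=C\cap Y_\pm$ are positively transverse links disjoint from $T_\pm$.

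\smallskip\noindent\emph{Step 1: the open books.} The section $f=\sigma\otimes s$ of $\mathcal{L}^k$ is a function on $Y=Y_\pm$, and $df|_\xi$ is an orientation-preserving isomorphism along its zero set $T_\pm\cup B_\pm$. Put $\vartheta=\arg f$. From $df/f=ik\alpha+\nabla f/f$ we get
$$|f|\;d(\alpha/|f|)\wedge d\vartheta=h\cdot\alpha\wedge d\alpha,\qquad h=k+\Imag\frac{\nabla_Rf}{f}+\frac{|\partial_\xi f|^2-|\bar\partial_\xi f|^2}{|f|^2}.$$
The bounds on $s$ and $\sigma$ give a constant $\kappa_1$ with
$$h\ge k-\frac{\kappa_1\sqrt k}{|s|}-\frac{\kappa_1}{|s|^2}+\Big|\frac{\partial_\xi f}{f}\Big|^2.$$
A point with $|s|\le\eta/2$ has distance at least $\eta/(2\kappa\sqrt k)$ from $T_\pm$. So $|\nabla\sigma/\sigma|\le\kappa_2\sqrt k$ at such points, for some $\kappa_2$. Let $\eta_1=\min(\eta/2,\eta/4\kappa_2)$. Where $|s|\le\eta_1$, inequality \eqref{eq:levi} gives $|\partial_\xi f/f|\ge\eta\sqrt k/(4|s|)$, and so $h>0$. Where $|s|\ge\eta_1$, we have $h\ge k-O(\sqrt k)>0$. Lemma \ref{lem:giroux} now yields (1).

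\smallskip\noindent\emph{Step 2: the components of $C$.} First, $B_+$ is non-empty. Otherwise, transversality at a minimum of $|s|$ shows that $|s|\ge\eta$ on $Y_+$, so that $d\vartheta(R)\ge k/2$. Then
$$2\pi\int_{T_+}\alpha=\int_{Y_+}d\alpha\wedge d\vartheta\ge\frac k2\int_{Y_+}\alpha\wedge d\alpha,$$
which is false for large $k$.

Next, we adapt Donaldson's proof of the Lefschetz hyperplane theorem \cite{don}. Let $C^+=s^{-1}(0)\cap W^+$. Fix $\rho:W^+\to[0,1]$ which equals $1$ on $\partial W^+$ and vanishes exactly outside small open collars of $\partial W^+$. Fix $b>\log\kappa$ and $\lambda$ with $e^{b-\lambda}<\eta$, and put
$$\Psi=\log|s|+\lambda\rho,\qquad W_b=\{\Psi\le b\}\supset C^+.$$
The set $W_b$ contains the connected set $\{\rho=0\}$. On $W_b\cap\partial W^+$ we have $|s|<\eta$, so $\Psi|_{\partial W^+}$ has no critical points there. At a critical point of $\Psi$ we have $\operatorname{Re}(\nabla s/s)=-\lambda\,d\rho$. Hence $|\nabla s|=O(1)$, which forces $|s|\ge\eta$. At such a point,
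$$-d(d\Psi\circ J)=d\Imag(\nabla s/s)-2\,d\Imag(\bar\partial s/s)+O(1)=-k\omega+O(\sqrt k).$$
So the Hessian of $\Psi$ has negative trace on every complex line, and its index is at least two. After perturbing $\Psi$ to a Morse function, we see that $W_b$ is obtained from a neighborhood of $C^+$ by attaching handles of index at least two.

It follows that $C^+\cap\{\rho=0\}$ lies in one component of $C^+$, and this component contains $B_+$. Thus every component of $C$ which meets $\{\rho=0\}$ meets $Y_+$. Any other component would lie in the collar of $Y_-$, and would have non-positive area by Stokes' theorem. This proves (2).

\smallskip\noindent\emph{Step 3: blowing up.} Extend $C$ by cylinders over $B_\pm$ and round the corners, enlarging $W$ accordingly. Subtracting from $f$ a suitable real function of $t$ in the collars caps off its zero set with a page at each end. Hence $[P_-\cup S\cup C\cup-P_+]$ is Poincar\'e dual to $k[\omega]/2\pi$. By Theorem \ref{thm:mohsen}, the points of $S\cap C$ are separated by a constant multiple of $k^{-1/2}$, so there are $O(k)$ of them. Make these intersections $\omega$-orthogonal \cite[Lemma 2.3]{gom} and blow them up. The proper transforms are disjoint and symplectic, and
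$$a\cdot a=\frac{k^2[\omega]^2}{4\pi^2}-4\,\#(S\cap C)>0.$$
Each further blow-up at a point of $S$ lowers $a\cdot a$ by one, so we can achieve (3).
\end{proof}

\section{Link Floer homology and its cobordism maps}\label{sec:hfl}

We follow the conventions of \cite{jmz}. A link $L\subset Y$ carries $m$ pairs of alternating basepoints $\bw$ and $\bz$, with at least one pair on each component. We write $\hflm(L)$ for the homology of the complex of $(-Y,-L)$ over $\F[v]$ in which disks avoid $\bw$ and are weighted by $v^{n_\bz}$. Setting $v=0$ gives $\hfl(L)$, and setting $v=1$ gives $\widehat{HF}(-Y,\bw)$. If $L=T\cup B$, there is also a version over $\F[v,v']$, in which $v'$ records the $\bz$ basepoints on $B$. A Seifert surface determines an Alexander grading $A$. We take $A$ to be the negative of the grading in \cite{z2}, so that $v$ and $v'$ lower it by one.

A decorated surface $\Sigma\subset W$ from $L_-$ to $L_+$ induces maps $F_{W,\Sigma,\s}$ from the groups of $L_+$ to those of $L_-$ \cite{z1}. They commute with the specializations above, and are defined over $\F[v,v']$ when $\Sigma=S\sqcup C$. We use three of their properties.

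\begin{enumerate}
\item[(Z1)] The composite of the maps for $(W_1,\s_1)$ and $(W_2,\s_2)$ is the sum of the maps for all $\s$ on $W_1\cup_YW_2$ which restrict to $\s_1$ and $\s_2$ \cite{z1}. There is only one such $\s$ if $H^1(W_i)\to H^1(Y)$ is onto for some $i$.
\item[(Z2)] At $v=1$, the map $F_{W,\Sigma,\s}$ is the graph cobordism map of a spine of $\Sigma_\bw$ \cite[Theorem C]{z1}. If $\Sigma_\bw$ is a single disk with one basepoint in $L_+$, then following this map by the free destabilizations $S^-_w$ at all but one basepoint of $L_-$ gives the usual map $F_{W,\s}$ on $\widehat{HF}$, for a path in $\Sigma_\bw$ \cite{z3}.
\item[(Z3)] If $a$ is the class obtained by capping $\Sigma$ with the chosen Seifert surfaces, then $F_{W,\Sigma,\s}$ changes $A$ by
$$-\tfrac12\big(\langle c_1(\s),a\rangle-a\cdot a+\chi(\Sigma_\bw)-\chi(\Sigma_\bz)\big)$$
\cite[Theorem 1.4]{z2}. For a rooted decoration, $\chi(\Sigma_\bw)=m_+$ and $\chi(\Sigma_\bz)=\chi(\Sigma)+m_-$.
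\end{enumerate}

\begin{lemma}\label{lem:blowup}
Let $(\widetilde W,\widetilde S)$ be the blow-up of $(W,S)$ at a point of $S$, with exceptional class $e$ satisfying $\widetilde S\cdot e=1$. Let $\tilde\s$ be the extension of $\s$ with $\langle c_1(\tilde\s),e\rangle=1$. Then $F_{\widetilde W,\widetilde S,\tilde\s}=F_{W,S,\s}$.
\end{lemma}

\begin{proof}
Isotope the dividing curves so that one passes through the point. The two cobordisms then differ by replacing a product cobordism between doubly pointed unknots, around the point, with its blow-up. The latter induces the identity by \cite[Theorem 1.7]{z2}, because $c_1(\tilde\s)$ and $c_1(\tilde\s-PD[\widetilde S])$ take the values $1$ and $-1$ on $e$. Now apply (Z1).
\end{proof}

We recall the transverse invariant \cite{bvv}. Put $L$ in braid position with respect to a supporting open book \cite{pav}, with one pair of basepoints for each strand. Positive Markov stabilization lets us realize any sufficiently large number of pairs on each component. A system of arcs cutting the page into disks, each pierced by one strand, determines a Heegaard diagram on the union of two pages. One page contains $\bw$ and the other contains $\bz$. There is a unique generator $\bx$ on the first page, and no holomorphic disk avoiding $\bw$ leaves it. Its classes are $\tm(L)$ and $\that(L)$, and they lie in the $\spinc$ structure $\s_\xi$. For a doubly pointed knot, $\tm$ becomes $c(\xi)$ at $v=1$.

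By \cite[\S8]{jmz}, these classes are well defined for any number of basepoints. Whether $\that$ vanishes does not depend on that number \cite{tn}. We need only three elementary cases of the naturality theorem of \cite{jmz}.

\begin{theorem}[{\cite[Theorem 1.2]{jmz}}]\label{thm:jmz}
The sum $\sum_\s F_{W,\Sigma,\s}$ sends the transverse invariant of $L_+$ to that of $L_-$ in each of the following cases.
\begin{enumerate}
\item[(a)] $(W,\Sigma)$ is a product, and $L_+$ has one extra pair of basepoints, which contributes a half-disk to $\Sigma_\bw$.
\item[(b)] $L_+$ is obtained from the braid $L_-$ by adding a positive half twist, and $\Sigma$ is the corresponding band cobordism, with the band in $\Sigma_\bz$.
\item[(c)] $W$ is the trace of a Legendrian surgery away from $L_-$, and $\Sigma$ is a product.
\end{enumerate}
\end{theorem}

Now let $L$ be a binding with page $P$. The group $\hfl(L)$ vanishes above the Alexander grading
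$$A_{\mathrm{top}}=\tfrac12(m-\chi(P)),$$
and has rank one in this grading \cite{oscontact,juh}. The variables lower $A$, so the same is true of $\hflm(L)$, in one or two variables. Moreover, setting the variables to zero is an isomorphism in grading $A_{\mathrm{top}}$. We write $\Theta(L)$ for the generator of this grading in any of these groups.

\begin{lemma}\label{lem:top}
If $L$ is a binding, then $\that(L)=\Theta(L)$.
\end{lemma}

\begin{proof}
The class $\that(L)$ is non-zero by \cite[Theorem 1.1]{tn}. We claim that its grading is $\frac12(sl(L)+m)$, which equals $A_{\mathrm{top}}$. For doubly pointed knots, this formula is \cite[Theorem 4.1]{osti}. By (Z3), its two sides change by the same amount under moves (a) and (b) of Theorem \ref{thm:jmz}. Move (b) turns $L$ into a knot whose invariant is still non-zero, and move (a) relates this knot to a doubly pointed one.
\end{proof}

Suppose that $\Sigma\subset W$ is a smooth cobordism between bindings with a rooted decoration, and that $\s$ is balanced. By \eqref{eq:balanced} and (Z3), the map $F_{W,\Sigma,\s}$ takes the top grading to the top grading. So there is an element $n(W,\s)\in\F$, the same for all versions, such that
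\begin{equation}\label{eq:n}
F_{W,\Sigma,\s}(\Theta(L_+))=n(W,\s)\cdot\Theta(L_-).
\end{equation}
We suppress $\Sigma$ from this notation. Rooted decorations glue to rooted decorations, and both sides of \eqref{eq:balanced} are additive under gluing. Thus $n$ obeys the composition law (Z1).

Finally, we explain how to forget a sublink. Let $L=T\cup B$ with $T$ non-empty. Setting $v'=1$ erases the $\bz$ basepoints of $B$ and leaves its $\bw$ basepoints as free basepoints. Removing these with the maps $S^-_w$ gives an $\F[v]$-linear map
$$D:\hflm(T\cup B)\rightarrow\hflm(T).$$
Recall that $S_w^-$ is computed in a diagram where $w$ is encircled by small curves $\alpha_0$ and $\beta_0$ meeting in two points $\theta^\pm$. It sends $\mathbf{y}\times\theta^-$ to $\mathbf{y}$, and $\mathbf{y}\times\theta^+$ to zero.

\begin{lemma}\label{lem:forget1}
If $L=T\cup B$ is a binding with sufficiently many basepoints on each component, then $D(\Theta(L))=\tm(T)$.
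\end{lemma}

\begin{proof}
Braid $L$ about an auxiliary open book. The generator $\bx$ is a cycle over $\F[v,v']$, and it represents $\Theta(L)$ by Lemma \ref{lem:top}. Choose the arcs so that each strand of $B$ is cut off by a boundary-parallel arc; the other arcs form a system for $T$. Once the $\bz$ basepoints of $B$ are erased, we may isotope the $\beta$ curves within the second page so that they come from a monodromy for $T$ fixing a collar containing the boundary-parallel arcs. Isotopies in the second page preserve $\bx$, as in the proof of invariance in \cite[\S3]{bvv}.

The result is the diagram for $T$, freely stabilized at the $\bw$ basepoints of $B$. Each new coordinate of $\bx$ is the point $\theta^-$, since the small bigons avoiding $\bw$ end there. So $D(\bx)$ is the distinguished generator for $T$.
\end{proof}

\begin{lemma}\label{lem:forget2}
Let $S$ and $C$ be disjoint link cobordisms in $W$. Suppose that $S$ has non-empty ends and a rooted decoration, and that every component of $C$ meets $Y_+$. Then $C$ has a rooted decoration, with as many basepoints as we like on each boundary component, such that
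$$D\circ F_{W,S\sqcup C,\s}=F_{W,S,\s}\circ D.$$
\end{lemma}

\begin{proof}
Give $C$ a Morse function without local maxima. We decorate $C$ so that, read upwards, it consists of births of doubly pointed unknots and of bands in $C_\bz$ joining distinct $\bz$-arcs. This is possible because a birth followed by a band inserts a pair of basepoints wherever one is needed. The region $C_\bw$ is then a union of strips and half-disks, so the decoration is rooted. Extend this to a decomposition of $(W,S\sqcup C)$ into the elementary cobordisms of \cite{z1}. It suffices to check that $D$ commutes with each elementary map.

A birth in $C$, turned around, is a death. At $v'=1$ its map is $S^-_w$, by definition. The map for a band in $C_\bz$ counts triangles in a triple diagram, two of whose systems of curves differ by an isotopy across $\bz$ basepoints of $C$. When those basepoints are erased, it becomes the transition map between two diagrams of the same based link. (These are the computations behind \cite[Theorem C]{z1}.) Both maps commute with $D$.

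In the remaining pieces, $C$ is a product. At $v'=1$, the position of its $\bz$ basepoints plays no role in the counts which define the map. We may therefore move each of them next to a $\bw$ basepoint of $C$. This replaces $C$ by thin tubes between small unknots, and turns the maps $S_w^-$ into death maps. A thin tube capped off at one end is isotopic to a small disk at the other end. The required commutation now follows from (Z1).
\end{proof}

\section{Cobordisms between bindings}\label{sec:bindings}

This section is devoted to the following special case of the main theorem.

\begin{theorem}\label{thm:bindings}
Let $\Sigma$ be a symplectic cobordism between bindings in a strong symplectic cobordism $(W,\omega)$. Suppose that $\Sigma$ has a rooted decoration and that $a\cdot a=0$. Then $n(W,\s_\omega)=1$.
\end{theorem}

We begin with a way of detecting $n$ in a closed manifold. Let $(P,\phi)$ be an open book for $(Y,\xi)$ with connected binding and genus at least two, and let $\delta$ denote the positive Dehn twist about $\partial P$. A page-framed 2-handle along the binding gives a cobordism $E(\phi)$ from $Y$ to a closed surface bundle $M(\phi)$ over the circle. The belt circle $K^*$ is a section of $M(\phi)$.

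Choose positive Dehn twists about non-separating curves whose product with $\phi$ is a power of $\delta$. They determine a Lefschetz fibration $Z_+\to D^2$ with closed fibers and boundary $-M(\phi)$, which has a section bounded by $K^*$. The manifold $X'=E(\phi)\cup Z_+$ has a canonical $\spinc$ structure $\kk$, for which the fibers and the disks parallel to the core of the handle are complex. The twists can be chosen so that $b_2^+(X')>1$ and the mixed map of \cite{os4} satisfies
\begin{equation}\label{eq:cap}
F^{\mathrm{mix}}_{X',\kk}(1)=c^+(\xi)\in HF^+(-Y),
\end{equation}
where $1$ is the top generator of $HF^-(S^3)$. Indeed, let an initial segment of the twists produce a positive monodromy for a homology sphere. Apply \cite[Lemma 1]{pla} to the remaining twists, and naturality under Stein cobordisms \cite{ghi,ht} to the initial segment, as in \cite[Lemma 2.12]{ghi}. We call such an $X'$ a \emph{standard cap}.

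\begin{lemma}\label{lem:closed}
Let $\Sigma\subset W$ be a smooth cobordism between bindings with a rooted decoration, where $L_+$ is a doubly pointed knot whose page has genus at least two. Let $Z=X\cup W\cup X'$ be a closed 4-manifold, where $X'$ is a standard cap. Suppose $Z$ has a symplectic form $\Omega$ whose class vanishes on $H_2(Y_\pm)$, such that $\s_\Omega$ is balanced on $W$ and equals $\kk$ on $X'$. Then $n(W,\s_\Omega)=1$.
\end{lemma}

\begin{proof}
Regard $Z$ as a cobordism from $S^3$ to $S^3$. By \eqref{eq:cap} and the composition law \cite{os4},
$$F^+_{X,\s_\Omega}\circ F^+_{W,\s_\Omega}(c^+(\xi_+))=\sum_\s F^{\mathrm{mix}}_{Z,\s}(1).$$
Each $\s$ in the sum differs from $\s_\Omega$ by the dual of a class coming from $H_2(Y_-)\oplus H_2(Y_+)$. So $c_1(\s)\cdot[\Omega]=c_1(\s_\Omega)\cdot[\Omega]$. By \cite[Theorem 1.1]{ossymp}, the only non-zero term with this property is that of $\s_\Omega$, and that term is non-zero. Hence $F_{W,\s_\Omega}(c(\xi_+))\neq0$. At $v=1$ the class $\Theta(L_+)$ becomes $c(\xi_+)$, so (Z2) shows that $F_{W,\Sigma,\s_\Omega}(\Theta(L_+))\neq0$.
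\end{proof}

We will construct $\Omega$ using Gompf's theorem \cite[Theorem 10.2.18]{gs}, whose proof gives the following. Suppose a class $u\in H^2(Z;\mathbb{R})$ is positive on every component of every fiber of a Lefschetz fibration $Z\to S^2$. Then, for small $\epsilon>0$, the class $\epsilon u+PD[\text{fiber}]$ contains a symplectic form which is positive on the fibers.

Next, we compute $n$ for a family of model cobordisms. Let $(P,\phi)$ be any open book for $(Y,\xi)$, with binding $L$. Let $Q$ be a connected surface with boundary $-L\sqcup K$, where $K$ is a circle, and suppose $P'=P\cup Q$ has genus $g\ge2$. Extend $\phi$ over $Q$ by the identity. Attach $Q\times D^2$ to $[0,1]\times Y$ along $L\times D^2$, using the page framing; this amounts to attaching 1-handles. Then attach $(-1)$-framed 2-handles along $N$ curves parallel to $K$, lying in distinct pages. The result is a cobordism
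$$V=V(\phi,Q,N)$$
from $(P,\phi)$ to $(P',\phi\delta^N)$. It contains a copy of $Q$ joining the bindings, to which we give any rooted decoration with one pair of basepoints on $K$.

Here $a=0$, and every $\spinc$ structure on $V$ is balanced. The attaching curves are null-homologous and have pairwise linking numbers zero, so $H^1(V)$ surjects onto the first cohomology of either end. The core of the $i$th 2-handle closes up in a page to a surface $\Gamma_i$ of genus $g$ and square $-1$. A $\spinc$ structure on $V$ is determined by its restriction to $Y$ and the values of $c_1$ on the $\Gamma_i$. Let $\kk_V$ be the one which restricts to $\s_\xi$ and satisfies $\langle c_1,\Gamma_i\rangle=1-2g$ for all $i$.

\begin{lemma}\label{lem:model}
$n(V,\kk_V)=1$.
\end{lemma}

\begin{proof}
The class $\Theta(L)$ lies in $\s_\xi$. So, among the $\spinc$ structures with $\langle c_1,\Gamma_i\rangle=1-2g$ for all $i$, only $\kk_V$ can have $n\neq0$.

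Suppose first that $\phi$ is a product of positive Dehn twists about homologically non-trivial curves. Let $X$ be the corresponding Lefschetz fibration with fiber $P$, and let $X'$ be a standard cap for $(P',\phi\delta^N)$. Then $Z=X\cup V\cup X'$ is a Lefschetz fibration over $S^2$ with a section $\Gamma_0\subset X'$. Its reducible fibers consist of the $\Gamma_i$ together with spheres meeting $\Gamma_0$. Apply Gompf's theorem with $u$ dual to $\Gamma_0-\frac12\sum_{i\ge1}\Gamma_i$. The class of the resulting form vanishes on the second homology of both ends of $V$, because these ends miss $\Gamma_0$, the $\Gamma_i$ and some fiber. The $\Gamma_i$ are symplectic, so $c_1$ takes the value $1-2g$ on them. Lemma \ref{lem:closed} gives $n(V,\kk_V)=1$.

In general, choose homologically non-trivial curves $c_1,\dots,c_r\subset P$ so that $\psi=\phi\tau_{c_1}\cdots\tau_{c_r}$ is a product of the kind just considered. (Write $\phi$ as a word in such twists, and cancel the negative ones.) Attaching 2-handles along these curves gives cobordisms $U$ from $(P,\phi)$ to $(P,\psi)$ and $U'$ from $(P',\phi\delta^N)$ to $(P',\psi\delta^N)$. The attaching regions are disjoint from those of $V$, so
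$$V(\phi,Q,N)\cup U'=U\cup V(\psi,Q,N),$$
compatibly with the decorated surfaces and the classes $\Gamma_i$. Every $\spinc$ structure on $U$ or $U'$ is balanced. The curves $c_j$ can be Legendrian realized on pages, so $\sum_\s n(U,\s)=1$ by Theorem \ref{thm:jmz}(c) and Lemma \ref{lem:top}. Now sum $n$ over the $\spinc$ structures on the union with $\langle c_1,\Gamma_i\rangle=1-2g$ for all $i$. By (Z1),
$$n(V(\phi,Q,N),\kk_V)\cdot\sum_\s n(U',\s)=\sum_\s n(U,\s)\cdot n(V(\psi,Q,N),\kk_V)=1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bindings}]
Let $(P_\pm,\phi_\pm)$ be the two open books, and take $\alpha_\pm$ to be Giroux forms. We will find a model cobordism $V_+$ such that $W\cup V_+$ splits as a model cobordism followed by a cobordism to which Lemma \ref{lem:closed} applies.

\smallskip\noindent\emph{Step 1: two symplectic surface bundles.} Let $\Sigma_+$ be a connected surface of genus two with boundary $-L_+$. Form
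$$W'=W\cup(\Sigma_+\times D^2),$$
gluing along $L_+\times D^2$ so that the pages are radial. Every component of $\Sigma$ meets $Y_+$, so $\widehat\Sigma=\Sigma\cup\Sigma_+$ is connected.

At a point of $\Sigma_+$, the 2-forms with positive square which are positive on $\Sigma_+$ form a contractible set. So $\omega$ extends to such a form on $TW'|_{\Sigma_+}$ and then, by the relative Poincar\'e lemma, to a closed form near $\Sigma_+$. After shrinking $D^2$, the manifold $W'$ and all the surfaces $\Sigma_+\times\{q\}$ are symplectic. Round the corners. The upper boundary $M_+$ of $W'$ then fibers over the circle with symplectic fibers $P_+\cup\Sigma_+$. (This is a variant of Eliashberg's handle \cite{eli}.)

Because $a\cdot a=0$, the page framing of $L_-$ extends to a normal framing of $\widehat\Sigma$. Let $\mathcal{N}$ be the union of a collar of $Y_-$ with a thin tubular neighborhood $\widehat\Sigma\times D^2$. After rounding, its upper boundary $M_-$ fibers over the circle with symplectic fibers $P_-\cup\widehat\Sigma$. Let $W''$ be the closure of $W'\setminus\mathcal{N}$, a symplectic cobordism from $M_-$ to $M_+$.

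Fix an interior point $x\in\Sigma_+$, and arrange that the two product structures agree near $x$. Let $\Delta=\{x\}\times D^2\subset\Sigma_+\times D^2$ and $\Delta_-=\Delta\cap\mathcal{N}$. Remove a disk around $x$ from $\Sigma_+$ and from $\widehat\Sigma$ to get $Q_+$ and $Q_-$, and put $P'_\pm=P_\pm\cup Q_\pm$. Then $M_\pm$ is the bundle $M(\phi_\pm)$ of the open book $(P'_\pm,\phi_\pm)$, with sections $K^*_+=\partial\Delta$ and $K^*_-=\partial\Delta_-$.

Up to homotopy, $\mathcal{N}\setminus\Delta_-$ is $Y_-$ with 1-cells attached, so $\omega$ is exact there. Hence $[\omega]$ vanishes on $H_2(M_-\setminus K_-^*)$. The same argument applies to $M_+$. Thus
\begin{equation}\label{eq:class}
[\omega|_{M_\pm}]\text{ is a positive multiple of }PD[K_\pm^*].
\end{equation}

\smallskip\noindent\emph{Step 2: two decompositions.} Choose $N$ so that $\phi_-\delta^N$ is a product of positive Dehn twists about non-separating curves in $P'_-$. This is possible because $\delta$ is central and, by the chain relation, is such a product beginning with any prescribed non-separating twist.

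Choose an almost complex structure tamed by $\omega$ which is a product near $\Delta$. Blow up $W'$, as an almost complex manifold, at $N$ interior points of $\Delta_-\setminus\widehat\Sigma$ lying on distinct radii. Let $\tilde\s$ be the canonical $\spinc$ structure of the blow-up. Let $\nu$ be a fiberwise tubular neighborhood of the proper transform of $\Delta_-$, and let $\nu'$ be a thinner one of the proper transform of $\Delta$.

Blowing up a point on a section of a surface bundle creates a Lefschetz singularity whose vanishing cycle encircles the section. Therefore removing $\nu$ from the blow-up of $\mathcal{N}$ leaves $V_-=V(\phi_-,Q_-,N)$. Likewise, removing $\nu'$ from the blow-up of $W'$ leaves $W\cup V_+$, where $V_+=V(\phi_+,Q_+,N)$. We obtain
\begin{equation}\label{eq:two}
W\cup V_+=V_-\cup W_N,\qquad\text{where }W_N=(W''\cup\nu)\setminus\nu'.
\end{equation}
Here $W_N$ is a cobordism from $(P'_-,\phi_-\delta^N)$ to $(P'_+,\phi_+\delta^N)$, and $\widehat\Sigma$ meets it in an annulus joining the bindings. Give $Q_+$ a rooted decoration with one pair of basepoints at the top. Isotope the resulting decoration of $\Sigma\cup Q_+$ so that it is a product on this annulus.

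Clearly $\tilde\s|_W=\s_\omega$. Let $g$ be the genus of $P_-'$. The surface $\Gamma_i\subset V_-$ represents the class of a fiber of $M_-$ minus the $i$th exceptional class. So $\langle c_1(\tilde\s),\Gamma_i\rangle=(2-2g)-1$, which shows that $\tilde\s|_{V_-}=\kk_{V_-}$. Finally, $\tilde\s$ is balanced on $W$ and on $V_\pm$, and hence on $W_N$.

\smallskip\noindent\emph{Step 3: closing up $W_N$.} Let $X$ be the Lefschetz fibration with fiber $P_-'$ given by the positive factorization of $\phi_-\delta^N$. The union of $X$, $\nu$ and a collar of $M_-$ is a Lefschetz fibration $Z_-\to D^2$ with closed irreducible fibers, and it has a section bounded by $K_-^*$. The union of $\nu'$ and a collar of $M_+$ is $E(\phi_+\delta^N)$. Complete this to a standard cap $X'=E(\phi_+\delta^N)\cup Z_+$, and set
$$Z=X\cup W_N\cup X'=Z_-\cup W''\cup Z_+.$$

Each of $Z_\pm$ embeds in a Lefschetz fibration over $S^2$ with irreducible fibers, to which its section extends. Gompf's theorem therefore gives a symplectic form on $Z_\pm$ which is positive on the fibers and whose class on $M_\pm$ is a multiple of $PD[K^*_\pm]$. By \eqref{eq:class}, we can scale this form so that its restriction to $M_\pm$ is cohomologous to that of $\omega$.

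Suppose $\omega_0$ and $\omega_0+d\beta$ are closed forms on a surface bundle $\vartheta:M\to S^1$, both positive on the fibers. If $\rho(t)$ increases from $0$ to $1$ and $\lambda$ is large, then
$$\omega_0+d(\rho(t)\beta)+\lambda\,dt\wedge d\vartheta$$
is a symplectic form on $[0,1]\times M$ which is positive on the fibers and restricts to the given forms on the two ends. Inserting such collars along $M_\pm$, we obtain a symplectic form $\Omega$ on $Z$ which equals $\omega$ on $W''$ and is positive on the fibers of $Z_\pm$.

The ends of $W_N$ have connected, null-homologous bindings. So their second homology is carried by the complements of the bindings, and these are isotopic into $M_\pm\setminus K^*_\pm$. By \eqref{eq:class}, the class $[\Omega]$ vanishes on the second homology of both ends.

We claim that $\s_\Omega=\tilde\s$ on $W''\cup\nu$. Both come from almost complex structures which are tamed by $\omega$ on $W''$, and for which the fibers are complex along $M_-$ and on $\nu$. Such structures form a contractible space, and the claim follows. The fibers are also complex on $\nu'$ and $Z_+$, so $\s_\Omega|_{X'}=\kk$. Lemma \ref{lem:closed} now gives $n(W_N,\tilde\s)=1$.

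\smallskip\noindent\emph{Step 4: conclusion.} The groups $H^1(V_\pm)$ surject onto the first cohomology of their ends. So (Z1) has a single term for each side of \eqref{eq:two}. Using Lemma \ref{lem:model}, we find
$$n(W,\s_\omega)\cdot n(V_+,\tilde\s)=n(V_-,\kk_{V_-})\cdot n(W_N,\tilde\s)=1.\qedhere$$
\end{proof}

\section{Naturality and obstructions to cobordisms}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement for $\that$ follows from that for $\tm$ by setting $v=0$.

We are free to add basepoints to $T_\pm$. To add a pair to $T_+$, stack a cobordism as in Theorem \ref{thm:jmz}(a) on top of $S$. To add a pair to $T_-$, push a finger of $S_\bw$ down to $T_-$; gluing a cobordism as in Theorem \ref{thm:jmz}(a) underneath recovers the original decoration. In both cases the new decoration is rooted, and the theorem for it implies the theorem for the old one.

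Suppose first that $[\omega]^2>0$. Let $\widetilde W$ be the blow-up, and $\widetilde S$ and $C$ the surfaces, provided by Proposition \ref{prop:divisor}. Put $L_\pm=T_\pm\cup B_\pm$, and let $\tilde\s$ be the canonical $\spinc$ structure of $\widetilde W$. Decorate $C$ as in Lemma \ref{lem:forget2}, and use enough basepoints for Lemma \ref{lem:forget1} to apply to $L_\pm$. By Theorem \ref{thm:bindings} and \eqref{eq:n},
$$F_{\widetilde W,\widetilde S\sqcup C,\tilde\s}(\Theta(L_+))=\Theta(L_-)$$
over $\F[v,v']$. Applying $D$ and using Lemmas \ref{lem:forget1} and \ref{lem:forget2}, we get
$$F_{\widetilde W,\widetilde S,\tilde\s}(\tm(T_+))=\tm(T_-).$$
By Lemma \ref{lem:blowup}, this map is $F_{W,S,\s_\omega}$.

For the general case, take a Stein domain $X_0$ with $b_2^+(X_0)>0$. Join it to a piece of the symplectization of $Y_+$ by a Weinstein 1-handle attached away from $T_+$. This gives a Liouville cobordism $W_0$ which contains a cylinder $S_0$ from $T_+$ to a link $T_0$; give $S_0$ the product decoration. Perturb the symplectic form on $W_0$ by a small closed form of positive square supported in the interior of $X_0$. Then $[\omega]^2>0$ on $W_0$.

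Inserting a long neck between $W$ and $W_0$ scales $W_0$ up, so we may assume that $[\omega]^2>0$ on $W\cup W_0$ as well. The theorem thus holds for both $W_0$ and $W\cup W_0$. Since $H^1(W_0)\to H^1(Y_+)$ is onto, (Z1) gives
\begin{align*}
F_{W,S,\s_\omega}(\tm(T_+))&=F_{W,S,\s_\omega}\circ F_{W_0,S_0,\s_\omega}(\tm(T_0))\\
&=F_{W\cup W_0,S\cup S_0,\s_\omega}(\tm(T_0))=\tm(T_-).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contact}]
We may assume that the path $\gamma$ is embedded and parallel to $\partial_t$ in the collars. The forms $e^t\alpha_\pm$ extend to a primitive of $\omega$ on a neighborhood of $\gamma$. Adding the differential of a function which is locally constant on the collars, we can prescribe this primitive along $\gamma$. In particular, we can make its Liouville field non-zero and tangent to $\gamma$.

The Liouville flow of a small transverse unknot near the start of $\gamma$ then sweeps out a symplectic annulus $S$ close to $\gamma$. Give $S$ the product decoration, with one pair of basepoints at each end. Apply Theorem \ref{thm:main}, set $v=1$, and use (Z2).
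\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonzero}]
The first claim is immediate. For the second, remove a small Darboux ball in which the surface is a linear disk. What remains is a symplectic cobordism to $T$ from the standard transverse unknot in $S^3$. This unknot is a binding, so its invariant is non-zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
We perturb the Lagrangian cobordism $\Lambda$ to a symplectic one, following an observation of Eliashberg; compare \cite{cghs}. Near each boundary component, write the contact form as $dz+y\,d\varphi$, where $\varphi$ parametrizes the component. The functions $-ze^t$ and $ye^t$ are fiber coordinates on $T^*\Lambda$ in the collar, and we extend them to a Weinstein neighborhood of $\Lambda$. For small $c>0$, the graph of $ce^t\,d\varphi$ is the cylinder over the positive transverse pushoff.

Every component of $\Lambda$ meets the convex end. So, taking the constants $c$ much larger there than at the concave end, we can extend these forms to a 1-form $\mu$ on $\Lambda$ with $d\mu>0$. For small $\epsilon>0$, the graph of $\epsilon\mu$ is a symplectic cobordism between the pushoffs. Now apply Corollary \ref{cor:nonzero}.
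\end{proof}

We close by returning to the examples in \cite[\S5]{bal}. Baldwin exhibits infinitely many pairs of closed braids $T_{h^nw_1}$ and $T_{h^nw_2}$ which have the same link type and self-linking data, but satisfy $\widehat\theta(T_{h^nw_1})=0$ and $\widehat\theta(T_{h^nw_2})\neq0$. Corollary \ref{cor:nonzero} shows that these links differ by much more than transverse isotopy. No strong symplectic cobordism from the standard $S^3$ to itself contains a symplectic cobordism from $T_{h^nw_2}$ to $T_{h^nw_1}$ all of whose components reach the convex end.

\end{document}
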